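# Convergence to equilibrium for the infinite Toda lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the infinite Toda lattice, started far from equilibrium, converges in law to a generalized Gibbs ensemble. The initial state may be any bounded, translation-ergodic state of finite entropy with a regular conditional law for the momenta. There is no smallness, low-density or mixing assumption, and no averaging in time. The limit is explicit in terms of a Dirichlet process. Among finite-entropy states with the same conserved densities, it maximizes entropy and is the only one invariant under the Toda hierarchy.

## 1. Introduction

### 1.1 The problem and previous results

Dudnikova, Komech, Ratanov and Suhov [1] proved that solutions of the linear wave equation with homogeneous, mixing random data converge in law to a Gaussian equilibrium. The question behind their work is whether an infinite Hamiltonian system, without noise or dissipation, relaxes to equilibrium. We answer it for a nonlinear wave equation, the Toda lattice

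$$\ddot q_x=e^{q_{x+1}-q_x}-e^{q_x-q_{x-1}},\qquad x\in\mathbb Z .$$

Relaxation is known for linear fields and harmonic crystals [1,2], for free particles and hard rods [3], and for finitely many nonlinear degrees of freedom coupled to a linear field [4]. For the Toda lattice, the limit is predicted to be a *generalized Gibbs ensemble*, determined by all the conservation laws [5,6]. The closest rigorous results are these.

* Guionnet–Memin [7] and Grava–Guionnet–Kozlowski–Little [8] proved static large deviation principles for these ensembles.
* In thermal equilibrium, Aggarwal [9] and Aggarwal–Nicoletti [10] described the motion of quasiparticles. Zhang–Liu [11] proved that KdV is mixing with respect to its invariant white noise.
* Out of equilibrium, Aggarwal–Nicoletti [12] proved the hydrodynamic limit for independent, slowly varying data of sufficiently low density. It concerns macroscopic averages of conserved quantities. For homogeneous data these averages are constant, and the result does not determine the law of the field.

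We prove convergence of that law. I know of no earlier theorem of this kind for an anharmonic chain.

### 1.2 Results

Put $b_x=\dot q_x$, $r_x=q_x-q_{x+1}$ and $a_x=e^{-r_x/2}$. The Lax matrix is

$$(Lw)_x=a_xw_{x+1}+b_xw_x+a_{x-1}w_{x-1}.$$

For a real polynomial $g=G'$, let $\Phi_g$ be the time-one map of the Hamiltonian $\operatorname{tr}G(L)$. These maps form the *Toda hierarchy*. The Toda flow is $\Phi_{t\lambda}$.

A *state* is a law $\mu$ of $L$, invariant under the shift $\theta$, such that $\|L\|$ is essentially bounded and $\mathbb E|r_0|<\infty$. Its *entropy* is $h(\mu)=\inf_\ell H_\ell(\mu)/\ell$, where $H_\ell$ is the differential entropy of $(r_x,b_x)_{1\le x\le \ell}$. Its *parameters* are the density of states and the mean stretch,

$$\nu(f)=\mathbb E f(L)_{00},\qquad r=\mathbb E r_0 .$$

A state is *sharp* if the spatial averages of $r_x$ and of each $(L^m)_{xx}$ converge almost surely to constants. Ergodic states are sharp.

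Let $\gamma(z)=r/2+\int\log|z-s|\,\nu(ds)$ be the Lyapunov exponent. Call $(\nu,r)$ *regular* if $\nu$ has a bounded density and $\gamma>0$ on $\mathbb R$. In that case set

$$n=\frac{\nu}{2\gamma},\qquad P=n(\mathbb R).$$

**Theorem A (the ensemble).** *Let $(\nu,r)$ be regular, and let $\mathcal S$ be the set of sharp finite-entropy states with these parameters. If $\mathcal S$ is nonempty, it contains exactly one state $\mathsf G_{\nu,r}$ invariant under all $\Phi_g$. This state is ergodic under the shift and maximizes $h$ on $\mathcal S$.*

*It is obtained as follows. Take independent $\lambda_j\sim n/P$ and $\beta_j\sim\mathrm{Beta}(1,P)$. Let $\mathbf J$ be the half-line Jacobi matrix whose spectral measure is the Dirichlet process*

$$\sum_{j\ge1}\beta_j\prod_{i<j}(1-\beta_i)\,\delta_{\lambda_j}.\tag{1.1}$$

*Then, for every continuous local function $f$, the Cesàro averages of $f(\theta^x\mathbf J)$ converge almost surely to $\mathsf G_{\nu,r}(f)$.*

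**Theorem B (convergence to equilibrium).** *Let $\mu_0$ be an ergodic state of finite entropy. Suppose that the conditional law of $b_0$, given all other entries of $L$, has an absolutely continuous density $\varrho$ on $\mathbb R$ with*

$$\mathbb E\int|\varrho'(b)|\,db<\infty.\tag{S}$$

*Then the parameters $(\nu,r)$ of $\mu_0$ are regular, and the law $\mu_t$ of the Toda lattice converges weakly to $\mathsf G_{\nu,r}$ as $t\to\pm\infty$.*

For example, the pairs $(r_x,b_x)$ may be i.i.d. with any compactly supported $C^1$ density. One may also add such i.i.d. pairs, however small, to any ergodic state. Unbounded data and exactly deterministic spacings are not covered, and we obtain no rate.

The relation $\nu=2\gamma n$ is the dressing equation of [5,6], and $P$ is their pressure parameter. Dirichlet processes are known to be the limiting spectral measures of high-temperature $\beta$-ensembles [13].

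The proof has three parts. An entropy argument shows that the conserved densities stay sharp uniformly in time (§4). Convexity of the tau function and symplectic duality show that limit points are invariant under the whole hierarchy (§6). We then classify the invariant states (§7).

## 2. Preliminaries

By scaling, assume $\|L\|\le1/4$ for the states in the theorems. Every auxiliary matrix will have spectrum in $I=[-\frac12,\frac12]$, so $r_x>0$. Allowing $a_x=0$ makes the space of such matrices compact in the product topology.

### 2.1 Standard facts

We use the following facts about the hierarchy [14,15,16]. The flow $\Phi_{sg}$ is given by $\dot q_x=g(L)_{xx}$ and $\dot L=[L,B_g]$, where $B_g$ is antisymmetric and $(B_g)_{yx}=\frac12g(L)_{yx}$ for $y>x$. One has $\Phi_{g+\tilde g}=\Phi_g\Phi_{\tilde g}$. With $F_k=\ell^2(x\le k)$,

$$\Phi_gL=O^*LO,\qquad O\text{ orthogonal},\qquad OF_k=e^{g(L)/2}F_k.\tag{2.1}$$

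The equations have finite range and bounded coefficients, so Picard iteration gives *finite propagation speed*. If two matrices agree on $[-c_0t,c_0t]$, their evolutions for time $t$ agree on the middle half of this interval up to $O(e^{-c_1t})$, where $c_1\to\infty$ as $c_0\to\infty$. The same holds for the linearized equations.

An *open chain* on $[1,N]$ has $a_0=a_N=0$. Let $\lambda_j,u_j$ be its eigenvalues and unit eigenvectors, and define the *phases* $\phi_j=q_1+\log u_j(1)^2$. The map $(q,b)\mapsto(\lambda,\phi)$ is a volume-preserving bijection [15,17], and $\Phi_g$ adds $g(\lambda_j)$ to $\phi_j$. The formulas of Heine and Cauchy–Binet give

$$\tau_k:=e^{q_1+\dots+q_k}=\sum_{|S|=k}\ \prod_{j\in S}e^{\phi_j}\!\!\prod_{i<j\in S}\!\!(\lambda_i-\lambda_j)^2,\qquad \frac{\tau_k\circ\Phi_g}{\tau_k}=\det\big(e^{g(L)}\big)_{[1,k]}.\tag{2.2}$$

Along $\Phi_{sg}$, the Lax equation gives

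$$\frac d{ds}\sum_{x\le k}f(L)_{xx}=\sum_{x\le k<y}f(L)_{xy}\,g(L)_{xy}.\tag{2.3}$$

The same bounded currents appear in the infinite chain. Hence $\Phi_g$ preserves parameters and sharpness.

Put $Q^m_k=\sum_{x\le k}(L^m)_{xx}$ and choose $g$ with $g(L)=u_ju_j^*$. Then $\partial q_x/\partial\phi_j=u_j(x)^2$, a doubly stochastic matrix. Together with (2.3), this shows that two open chains with the same spectrum satisfy

$$\|q-q'\|_p\le\|\phi-\phi'\|_p\quad(1\le p\le\infty),\qquad \|Q^m-Q'^m\|_1\le C_m\|\phi-\phi'\|_1.\tag{2.4}$$

For a block $B=(k,k+\ell]$ define

$$r_B=\frac{q_k-q_{k+\ell}}\ell,\qquad \nu_B(f)=\frac1\ell\sum_{x\in B}f(L)_{xx},\qquad \gamma_B(z)=\frac{r_B}2+\nu_B(\log|z-\cdot|).$$

For $\lambda\in I$ and $\eta>0$,

$$\ell\,\gamma_B(\lambda+i\eta)\ge-C_\eta.\tag{2.5}$$

Indeed, the corner entry of $(L_B-z)^{-1}$ has modulus $\prod a_x/|\det(L_B-z)|\le1/\eta$. Also $\operatorname{tr}f(L_B)-\ell\nu_B(f)$ is bounded for $f$ analytic near $I$, by polynomial approximation.

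The entropy $H_\ell$ is concave. It is also upper semicontinuous when the $\mathbb Er_x$ stay bounded: write it as a relative entropy with respect to $\prod(1+r_x)^{-2}dr_xdb_x$ and a uniformly integrable correction. Applying Liouville's theorem to a long open chain, followed by subadditivity and these two properties, gives $h(\Phi_g\mu)\ge h(\mu)$.

### 2.2 Regularity

**Lemma 1.** *Under the hypotheses of Theorem B, $(\nu,r)$ is regular.*

*Proof.* We use identities from Kotani theory [18]. Let $z=E+i\eta$ and $M_+=a_0^2(L_{[1,\infty)}-z)^{-1}_{11}$, and define $M_-$ symmetrically. Put

$$s_\pm=\operatorname{Im}M_\pm+\eta/2,\qquad s=s_++s_-,\qquad d=b_0-E-\operatorname{Re}(M_++M_-).$$

Since $M_\pm$ do not depend on $b_0$,

$$\partial_\eta\gamma=\mathbb E\operatorname{Im}(L-z)^{-1}_{00}=\mathbb E\frac s{d^2+s^2}\le\pi\,\mathbb E\|\varrho\|_\infty<\infty .$$

So $\nu$ has a bounded density, and $\gamma$ is continuous on $\mathbb C$.

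The recursion $M_+=a_0^2/(b_1-z-M_+\circ\theta)$ and the Thouless formula $\mathbb E\log|M_+/a_0|=-\gamma$ give

$$2\gamma=\mathbb E\log(1+\eta/\operatorname{Im}M_\pm)\ge\eta\,\mathbb E s_\pm^{-1}.$$

Hence $\mathbb Es^{-1}\le\gamma/\eta$, and

$$-\eta\,\partial_\eta\frac\gamma\eta=\frac\gamma\eta-\partial_\eta\gamma\ \ge\ \mathbb E\frac{d^2}{s(d^2+s^2)}.$$

Because $b_0$ and $b_{\pm1}$ have conditional densities, $1/|d|$ and $s$ are tight as $\eta\downarrow0$. The right side is therefore bounded below, so $\gamma/\eta\to\infty$. Since $\partial_\eta\gamma$ is bounded, $\gamma(E)>0$. ∎

### 2.3 The effective velocity

From now on $(\nu,r)$ is regular. Let $T\omega(\lambda)=2\int\log|\lambda-s|\,\omega(ds)$. For $|x|\le1$,

$$-\log|x|=1-|x|+\int_0^1(1-|x|/s)_+\frac{ds}s .$$

So $-T$ is positive semidefinite on $I$. Replacing $\int_0^1$ by $\int_\eta^1$ defines an operator $T_\eta$ with the same property. Its kernel is continuous and differs from that of $T$ by at most $2\log_+(\eta/|x|)$.

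Define $\mathcal Mw=2\gamma w-T(w\nu)$. This operator is symmetric in $L^2(\nu)$, and

$$\mathcal M1=r,\qquad \nu(w\,\mathcal Mw)\ge\nu(2\gamma w^2).\tag{2.6}$$

**Lemma 2.** *The operator $\mathcal M$ is invertible on $C^1(I)$, and $(\mathcal M^{-1}\lambda)'>0$ on $I$.*

*Proof.* Write $\mathcal Mw=rw+2\int\log|\lambda-s|\,(w(\lambda)-w(s))\,\nu(ds)$. Then

$$(\mathcal Mw)'=2\gamma w'+2\int\frac{w(\lambda)-w(s)}{\lambda-s}\,\nu(ds).$$

The integral is controlled by the $C^{1/2}$ norm of $w$. So for $\vartheta\ge0$, the operator $\mathcal M+\vartheta$ is Fredholm of index zero on $C^1(I)$. It is injective by (2.6), and hence invertible.

Let $v=(\mathcal M+\vartheta)^{-1}\lambda$. For large $\vartheta$ we have $v'>0$. By continuity in $\vartheta$, it suffices to show that $v'\ge0$ implies $v'>0$.

Fix $\lambda_0\in I$. Let $\beta(s)=(v(s)-v(\lambda_0))/(s-\lambda_0)\ge0$ on $I$, and $\beta=0$ elsewhere. Define

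$$U(\lambda)=\lambda-(r+\vartheta)v(\lambda_0)+2\int\log|\lambda-s|\,(s-\lambda_0)\beta(s)\,\nu(ds),\qquad \lambda\in\mathbb R.$$

On $I$ this equals $(2\gamma+\vartheta)(v-v(\lambda_0))$. It is nonnegative to the right of $I$. For $\lambda_0=1/2$ this follows from convexity, and decreasing $\lambda_0$ only increases $U$. Similarly $U\le0$ to the left of $I$.

Put $y(x)=1-2\int_{|s-\lambda_0|>x}\beta\,d\nu$. For $x,s>0$, the quantity $s\log\frac{x+s}{|x-s|}$ is nonnegative, and it is at least $2x$ when $s>x$. Therefore

$$2x\min_I\gamma\,\big(\beta(\lambda_0+x)+\beta(\lambda_0-x)\big)\le U(\lambda_0+x)-U(\lambda_0-x)\le2x\,y(x).$$

Since $\nu$ has a bounded density, $y'\le Cy$. As $y(1)=1$, we get $(2\gamma(\lambda_0)+\vartheta)v'(\lambda_0)=y(0)\ge e^{-C}$. ∎

## 3. Assigning eigenvalues to sites

Call a random open chain on $N$ sites *tame* if

$$\|L\|\le\tfrac12,\qquad H(q,b)\ge-C_0N,\qquad \mathbb E(|q_1|+|q_N|)\le C_0N .$$

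The restriction of a finite-entropy state, with $q_1$ independent and uniform on $[0,1]$, is tame.

We order the spectrum by a weighted version of the random Leja rule [19]. This replaces the eigenvector localization used in [9,12].

Take independent standard exponential variables $E_j$. At an auxiliary time $s$, let $\chi_s$ be the monic polynomial whose roots are the eigenvalues already selected, and let $K(s,\lambda)=\int_0^s\chi_{s'}(\lambda)^2ds'$. Select $\lambda_j$ when $e^{\phi_j}K(s,\lambda_j)$ reaches $E_j$.

Relabel the eigenvalues in order of selection, and let $\sigma_k$ be the $k$-th waiting time. At the $k$-th selection, $K$ equals

$$K_k(\lambda)=\sum_{i\le k}\sigma_i\prod_{j<i}(\lambda-\lambda_j)^2.$$

Put

$$\tilde q_k=\phi_k+2\sum_{j<k}\log|\lambda_k-\lambda_j|,\qquad Z_k=\sum_{i\ge k}e^{\phi_i}\prod_{j<k}(\lambda_i-\lambda_j)^2 .$$

Given the chain, the order has probability $\prod_ke^{\tilde q_k}/Z_k$, and the $\sigma_kZ_k$ are standard exponential variables.

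Let $\mathcal F_k$ be generated by $\lambda_1,\dots,\lambda_{k-1}$ and all the integers $\lfloor\log\sigma_i\rfloor$. For quantities attached to blocks of length $\ell$, write $\operatorname{Av}X_B=N^{-1}\sum_{k=1}^{N-\ell}\mathbb EX_{(k,k+\ell]}$.

**Lemma 3.** *The following bounds hold for tame chains. They depend on the chain only through $C_0$.*

*(a) For each $m\geq 1$,*
$$\mathbb E\sum_k\Big(|\tilde q_k-q_k|+|\log\sigma_k+q_k|+\Big|\sum_{j\le k}\lambda_j^m-Q_k^m\Big|\Big)\le C_mN.$$

*(b) For $\mathcal F_k$-measurable functions $\Theta_k\ge0$ on $I$,*
$$\sum_k\mathbb E\,\Theta_k(\lambda_k)\le CN+\sum_k\mathbb E\log\int_Ie^{\Theta_k}d\lambda .$$

*(c) For $\eta>0$, $B=(k,k+\ell]$ and all $\lambda\in I$,*
$$0\le\frac1\ell\log\frac{K_{k+\ell}(\lambda)}{K_k(\lambda)}\le2\gamma_B(\lambda+i\eta)+e_B,$$
*where $e_B\ge0$ does not depend on $\lambda$, and $\operatorname{Av}e_B\to0$ as $\ell\to\infty$, uniformly in $N$.*

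*Proof.* (a) The vector $w=e^{q_1/2}\prod_{j<k}(L-\lambda_j)\delta_1$ is supported in $[1,k]$. It satisfies $w_k=e^{q_k/2}$ and $\|w\|^2=Z_k$. Thus $\Delta_k:=\log Z_k-q_k\ge0$.

Let $|z|=1$ and $w'=(z-L)^{-1}w$. Polynomials in $L$ of degree less than $N-1$ have zero $(N,1)$ entry, so $w'_N=e^{q_N/2}/\prod_{j\ge k}(z-\lambda_j)$. Solving rows $N,\dots,k+1$ gives

$$w'_k=e^{q_k/2}\frac{\det(z-L_{(k,N]})}{\prod_{j\ge k}(z-\lambda_j)} .$$

Hence $\log|w'_k|-q_k/2$ has mean zero on the unit circle and is at most $\log2+\Delta_k/2$. Its $L^1$ norm, and so each Fourier coefficient, is $O(1+\Delta_k)$. The $m$-th coefficient is $(2m)^{-1}\big(\sum_{j\ge k}\lambda_j^m-\operatorname{tr}L_{(k,N]}^m\big)$. It follows that

$$\Big|\sum_{j\le k}\lambda_j^m-Q^m_k\Big|\le C_m(1+\Delta_k).$$

Let $H_*$ be the conditional entropy of the order given the chain. By (2.2) with $k=N$, we have $\sum\tilde q_k=\sum q_k$. Therefore

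$$H_*=\mathbb E\sum(\log Z_k-\tilde q_k)=\mathbb E\sum\Delta_k,\qquad \mathbb E\sum|\tilde q_k-q_k|\le2H_* .$$

The change of variables $\phi\mapsto\tilde q$ preserves volume. So the ordered sequence $(\lambda_k,\tilde q_k)_k$ has entropy $H(q,b)+H_*$. The $\lambda_k$ lie in an interval of length one. Bounding the entropy of $\tilde q$ by the first moments of its increments gives

$$-C_0N+H_*\le N\log(C+CH_*/N).$$

Thus $H_*\le CN$. Since $\log\sigma_k+q_k=\log(\sigma_kZ_k)-\Delta_k$, this proves (a).

(b) The same computation gives $H(\lambda_1,\dots,\lambda_N)\ge-CN$. By (a), the integers $\lfloor\log\sigma_i\rfloor$ have joint entropy at most $CN$. So $\sum_kH(\lambda_k\mid\mathcal F_k)\ge-CN$, and (b) is the entropy inequality.

(c) With $z=\lambda+i\eta$,

$$\frac{K_{k+\ell}(\lambda)}{K_k(\lambda)}\le\sum_{i=k}^{k+\ell}\frac{\sigma_i}{\sigma_k}\prod_{k\le j<i}|z-\lambda_j|^2 .$$

Use $\log\sigma_i\le-q_i+\log(\sigma_iZ_i)$ in the numerator and (a) in the denominator. The sequence $\sum_{j\le i}\lambda_j^m-Q_i^m$ has bounded increments. By (a), its maximal modulus on a block is therefore $O(\sqrt\ell)$ on average.

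Now approximate $\log|z-s|$ uniformly by polynomials in $s$. The logarithm of the $i$-th term is at most $2(i-k)\gamma_{(k,i]}(z)$, plus an error that is independent of $i$ and $\lambda$ and has average $o(\ell)$. Applying (2.5) to $(i,k+\ell]$ finishes the proof. ∎

## 4. A law of large numbers, uniform in time

**Proposition 4.** *Let $\mu$ be a sharp finite-entropy state with regular parameters $(\nu,r)$. For $B=(0,\ell]$ and $f\in C(I)$,*

$$\lim_{\ell\to\infty}\ \sup_g\ \mathbb E_{\Phi_g\mu}\big(|r_B-r|+|\nu_B(f)-\nu(f)|\big)=0 .$$

Adding noise to the phases commutes with the dynamics, and it can raise the entropy per site only by a bounded amount. We show that fluctuations of the block averages would force a definite further gain.

*Proof.* **Step 1: nearly saturating the entropy.** Restrict $\mu$ to $[1,N]$. Let $\zeta$ be a random variable such that $|\zeta|$ has an exponential moment, and add independent copies of $\zeta$ to the phases. Let $H_N(\zeta)$ be the entropy of the resulting chain, and put $\bar H(\zeta)=\liminf_NH_N(\zeta)/N$.

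Independent noise does not decrease entropy. By (2.4), it moves each $q_x$ by $O(\log N)$ in mean. Hence $h(\mu)\le\bar H(\zeta)\le1+\log r$. Given $\epsilon\in(0,1)$, fix $\zeta$ with $\bar H(\zeta)>\sup\bar H-\epsilon^2$.

Fix $g$, and order the chain with phases $\phi_j+g(\lambda_j)+\zeta_j$. For large $N$ this chain is tame, with $C_0$ independent of $g$ and $\zeta$. In Steps 2–4, block quantities refer to this chain.

Let $M>0$, take new independent standard exponential variables $\xi_j$, and set

$$Y_j=\phi_j+g(\lambda_j)+\zeta_j-\log E_j+M\xi_j .$$

With the eigenvalues labelled increasingly, the mutual information between $\xi$ and $(\lambda,Y)$ is

$$H_N(\zeta-\log E+M\xi)-H_N(\zeta-\log E).$$

By the choice of $\zeta$, this is at most $\epsilon^2N$ for infinitely many $N$. We consider only those $N$.

**Step 2: a martingale.** The eigenvalue $\lambda_j$ is selected exactly when

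$$A_j(s)=M^{-1}\big(Y_j+\log K(s,\lambda_j)\big)_+$$

reaches $\xi_j$, and $A_j$ is constant afterwards. Consider the reference law under which $\xi$ is independent of $(\lambda,Y)$. Under this law, $A_j$ is the compensator of the selection of $\lambda_j$.

Fix a continuous $f$ with $0\le f\le1$. For $B=(k,k+\ell]$, let $S_B=\sum_{j\in B}f(\lambda_j)$. Let $A_B$ be the increase of $\sum_jf(\lambda_j)A_j(s)$ between selections $k$ and $k+\ell$.

For any fixed family of disjoint blocks, the exponential supermartingale

$$\prod_B\Big(e^{-\epsilon A_B}\prod_{j\in B}(1+\epsilon f(\lambda_j))\Big)$$

has reference mean at most one. Sum over all subfamilies of a partition into blocks, and apply the entropy inequality. Under the true law this gives

$$\epsilon\,\mathbb E\sum_B(S_B-A_B)_+\le2\epsilon^2N+N/\ell .$$

Averaging over the $\ell$ shifts of the partition,

$$\operatorname{Av}\,\ell^{-1}(S_B-A_B)_+\le2\epsilon+(\epsilon\ell)^{-1}.\tag{4.1}$$

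**Step 3: the growth of $K$.** Put $X_j^d=d^{-1}\log(K_j/K_{j-d})$. We claim that, for uniformly random $j$,

$$X^d_j(\lambda_j)-2\gamma(\lambda_j)\to0\quad\text{in probability, as }N\to\infty\text{ and then }d\to\infty.\tag{4.2}$$

Here $g$ and $\zeta$ are fixed. By sharpness and (2.4), averages over blocks of length $d$ therefore tend to $(\nu,r)$ in mean. Lemma 3(c) and the continuity of $\gamma$ give $\operatorname{Av}\int_I(X^d-2\gamma)_+\to0$.

Conversely, $\sum_jX_j^d\ge\log K_{N-d}-\log K_d$. Bound $K_{N-d}$ below by its $i$-th term. By Lemma 3(a), we can choose $i=N-o(N)$ with $\mathbb E\log\sigma_i=rN+o(N)$. The function $s\mapsto\int_I\log|\lambda-s|\,d\lambda$ is continuous, so $\operatorname{Av}\int_IX^d\ge\int_I2\gamma-o(1)$. Hence $\operatorname{Av}\int_I|X^d-2\gamma|\to0$.

The function $X_j^d$ is within $2/d$ of an $\mathcal F_j$-measurable function. Apply Lemma 3(b) to a large multiple of the indicator of the set where that function deviates from $2\gamma$. This proves (4.2).

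**Step 4: the compensator.** Fix $\delta\in(0,\frac12)$ and $\Xi\ge1$ with $\mathbb E\xi1_{\xi>\Xi}\le\delta$. Put $d=\lceil\delta M\rceil$. Call $j$ *good* if $\xi_j\le\Xi$ and

$$X_j^{id}(\lambda_j)\ge(1-\delta)\,2\gamma(\lambda_j)\qquad\text{for }1\le i\le\lceil\Xi/(\delta\min_I\gamma)\rceil .$$

The total increase of $A_j$ is $\xi_j$. By (4.2), the other indices therefore contribute at most $\delta+o(1)$ to $\operatorname{Av}\ell^{-1}A_B$, as $N\to\infty$ and then $M\to\infty$.

An index $j>k+\ell$ contributes to $A_B$ only if $\log(K_j/K_{k+\ell})(\lambda_j)<M\xi_j$. Since $K_k$ increases with $k$, a good index contributes only if

$$\xi_j\le\Xi,\qquad0<j-k\le\ell+d+\frac{M\xi_j}{(1-\delta)\,2\gamma(\lambda_j)} .$$

Let $W_k$ be the sum of $M^{-1}\delta_{\lambda_j}$ over all $j$ satisfying these two conditions. For $M\ge\ell$ its mass is at most $C_\delta$. By Lemma 3(c), the good indices contribute at most

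$$\int f(\lambda)\big(2\gamma_B(\lambda+i\eta)+e_B\big)\,W_k(d\lambda)$$

to $\ell^{-1}A_B$.

Under the true law, the $\xi_j$ are independent of the order. By Lemma 3(a), long blocks of the sequence $(\lambda_j)$ have empirical law close to $\nu$. So for uniformly random $k$, as $N\to\infty$ and then $M\to\infty$, the measure $W_k$ converges weakly in probability to

$$\mathbb E\Big[\Big(\delta+\frac{\xi}{(1-\delta)\,2\gamma(\lambda)}\Big)1_{\xi\le\Xi}\Big]\,\nu(d\lambda).$$

This limit is within $C\delta$ of $n$ in total variation. We may pass to the limit in the integral, because the functions $\gamma_B(\cdot+i\eta)-r_B/2$ are bounded and equicontinuous, and $r_B$ is uniformly integrable by (2.4) with $p=2$.

**Step 5: conclusion.** By Lemma 3(a), we may replace $S_B/\ell$ by $\nu_B(f)$. By (2.4), we may then remove the noise $\zeta$ from the block quantities. Both errors vanish as $\ell\to\infty$, *uniformly in $g$*. Letting $N\to\infty$ and then $M\to\infty$ in (4.1), we obtain

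$$\limsup_{\ell\to\infty}\sup_g\mathbb E_{\Phi_g\mu}\Big(\nu_B(f)-\int2\gamma_B(\lambda+i\eta)f\,dn\Big)_+\le2\epsilon+C_\eta\delta .$$

Since $\epsilon$ and $\delta$ are arbitrary, the left side is zero.

The bracket has mean $\int(2\gamma(\lambda)-2\gamma(\lambda+i\eta))f\,dn$, which tends to zero with $\eta$. As $\eta\to0$, the bracket converges uniformly to $\nu_B(f-T(fn))-r_B\,n(f)$. This last quantity therefore tends to zero in $L^1$, uniformly in $g$. By linearity, this holds for every continuous $f$.

With $f=2\gamma w$, the conclusion reads $\nu_B(\mathcal Mw)-r_B\,\nu(w)\to0$. Taking $w=1$ gives $r_B\to r$. Taking $w=\mathcal M^{-1}\lambda^m$ then gives $\nu_B(\lambda^m)\to r\nu(w)=\nu(\lambda^m)$. ∎

Fatou's lemma and the entropy properties in §2.1 now give the following.

**Corollary 5.** *Every weak limit of mixtures of the states $\Phi_g\mu$ is a sharp state with parameters $(\nu,r)$ and entropy at least $h(\mu)$.*

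## 5. Asymptotics of the tau function

Fix a polynomial $g$ and put $v=\mathcal M^{-1}(g-\nu(g))$. Then $\nu(v)=0$, by (2.6) and symmetry. Consider tame chains on $[-N,N]$, where $N=\lfloor c_0t\rfloor$, $c_0>\|v\|_\infty$ and $t\to\infty$. Define

$$V_t=t^{-2}\Big(\log\det\big(e^{tg(L)}\big)_{[-N,0]}-t\sum_{x\le0}g(L)_{xx}\Big).$$

By (2.2) and (2.3),

$$V_t=t^{-2}\int_0^t(t-s)\sum_{x\le0<y}g(\Phi_{sg}L)_{xy}^2\,ds.\tag{5.1}$$

In particular, $V_t$ is uniformly bounded.

We make two assumptions.

* $t^{-1}\max_x|q_x-q_0+rx|\to0$ in probability.
* The measures $t^{-1}\sum_x\delta_{x/t}\otimes\nu_{\{x\}}$ converge in law to $dy\,\nu_y(d\lambda)$, where $\nu_y=\nu$ outside a fixed closed interval $J\not\ni0$ of length $\delta$.

Let $\nu'$ be the average of $\nu_y$ over $J$, and let $y_0$ be the endpoint of $J$ nearest to $0$. Put $\varphi_y(s)=(s-y)_+$ for $y>0$ and $\varphi_y(s)=(y-s)_+$ for $y<0$.

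**Lemma 6.** *With $C$ depending only on $\nu,r,g$,*

$$\limsup\mathbb EV_t\le\tfrac12\nu(v\,\mathcal Mv)+\delta\,\mathbb E(\nu'-\nu)\big(\mathcal M\varphi_{y_0}(v)\big)+C\delta^2 .$$

*If $\nu_y\equiv\nu$, then $\mathbb EV_t\to\frac12\nu(v\,\mathcal Mv)$.*

*Proof.* Put $\Gamma(y,\lambda)=ry+\int_0^yT\nu_{y'}(\lambda)\,dy'$. Letting $t\to\infty$ and then $\eta\to0$ in (2.5) shows that $\Gamma$ is nondecreasing in $y$. In particular, $-r\le T\nu'\le0$, and $\nu'$ has no atoms.

Order the spectrum as in §3, indexing it by $[-N,N]$. By Lemma 3(a), the measures $t^{-1}\sum\delta_{(x/t,\lambda_x)}$ also converge to $dy\,\nu_y(d\lambda)$.

*Close pairs are negligible.* Let $R_\eta=\sum_{x\ne x'}\log_+(\eta/|\lambda_x-\lambda_{x'}|)$. For $\alpha>\eta$, let $\mathcal E_x$ be the event that no interval of length $2\eta$ contains more than $\alpha t$ of the $\lambda_{x'}$ with $x'<x$. Set

$$\Theta_x(\lambda)=\frac{1_{\mathcal E_x}}{2\alpha t}\sum_{x'<x}\log_+\frac\eta{|\lambda-\lambda_{x'}|}.$$

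By convexity,

$$e^{\Theta_x(\lambda)}\le1+\frac1{\alpha t}\sum_{x'<x}\Big(\sqrt{\eta/|\lambda-\lambda_{x'}|}-1\Big)_+,$$

so $\int_Ie^{\Theta_x}\le C$. Lemma 3(b) gives $\mathbb E[R_\eta1_{\mathcal E_N}]\le C\alpha t^2$. Since the limiting spectral distribution has no atoms, $\mathbb P(\mathcal E_N)\to1$ as $t\to\infty$ and then $\eta\to0$. Hence $R_\eta/t^2\to0$ in probability in the same limit.

*A variational formula.* The sum in (2.2) has $e^{O(t)}$ terms, so we may replace it by its largest term. Write $1_S(x)=1_{x\le0}+\chi_x$, where $\sum\chi_x=0$. Up to an error $o(t^2)$ in probability, $t^2V_t$ is the maximum over $\chi$ of

$$\sum_x\chi_x\Big(tg(\lambda_x)+\phi_x+2\!\!\sum_{x'\le0,\,x'\ne x}\!\!\log|\lambda_x-\lambda_{x'}|\Big)+\sum_{x\ne x'}\chi_x\chi_{x'}\log|\lambda_x-\lambda_{x'}| .$$

Express $\phi_x$ through $\tilde q_x$, and replace $\tilde q_x$ by $q_0-rx$ using Lemma 3(a). Regularize the logarithms, at cost $O(R_\eta)+O_\eta(t)$. Up to negligible errors, $V_t$ is then the maximum of

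$$\frac1t\sum_x\chi_x\big(g(\lambda_x)-\nu(g)-\Gamma_\eta(x/t,\lambda_x)\big)+\tfrac12\omega(T_\eta\omega),\qquad \omega=\frac1t\sum_x\chi_x\delta_{\lambda_x}.$$

Here $\Gamma_\eta$ is defined like $\Gamma$, using $T_\eta$ and the empirical measure.

Since $T_\eta$ is negative semidefinite, with $\omega_*=v\nu$ we have

$$\tfrac12\omega(T_\eta\omega)\le\omega(T_\eta\omega_*)-\tfrac12\omega_*(T_\eta\omega_*).$$

Now maximize over each $\chi_x$ separately. Let $t\to\infty$ and then $\eta\to0$, using bounded convergence. Because $g-\nu(g)+T\omega_*=2\gamma v$, we get

$$\limsup\mathbb EV_t\le\mathbb E\iint\big[\operatorname{sgn}(y)\,(2\gamma v-\Gamma(y,\cdot))\big]_+d\nu_y\,dy-\tfrac12\omega_*(T\omega_*).$$

If $\nu_y\equiv\nu$, then $\Gamma=2\gamma y$ and the right side equals $\frac12\nu(v\,\mathcal Mv)$. This value is attained in the limit by

$$\chi_x=1_{0<x<tv(\lambda_x)}-1_{tv(\lambda_x)<x\le0},$$

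after changing $o(t)$ entries to make the sum zero.

In general, suppose $y_0>0$; the other case is symmetric. On $J$ we have $\Gamma\ge2\gamma y_0$. Compared with the homogeneous case, $J$ therefore adds at most

$$\delta\,(\nu'-\nu)\big(2\gamma\varphi_{y_0}(v)\big)+O(\delta^2).$$

Beyond $J$ we have $\Gamma=2\gamma y+\delta T(\nu'-\nu)$, with $|T(\nu'-\nu)|\le r$. This region adds at most

$$-\delta\,\nu\big(\varphi_{y_0}(v)\,T(\nu'-\nu)\big)+O(\delta^2).$$

The sum of these two terms is the stated correction. ∎

## 6. Limit points are invariant under the hierarchy

**Proposition 7.** *Under the hypotheses of Theorem B, every limit point $\mu$ of $\mu_t$ as $t\to\pm\infty$ is invariant under all $\Phi_g$.*

*Proof.* Let $\mu_t\to\mu$ along a sequence $t\to+\infty$. We use §5 with $g=-\lambda$. For negative times, use $g=\lambda$ instead.

Fix a polynomial $f$ in finitely many entries of $L$, and put $f_x=f\circ\theta^x$. For a function $F$, let $\mathcal X_F=(\partial_bF,-\partial_qF)$ be its Hamiltonian vector field. For small real $\epsilon$, let $\Psi_\epsilon$ add $\epsilon\mathcal X_{\sum_x f_x}$ to $(q,b)$. This is a continuous local map of $L$ that commutes with the shift. Let $\nu^\epsilon$ be the density of states of $\Psi_\epsilon\mu$.

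For a polynomial $G$, shift invariance gives

$$\frac d{d\epsilon}\nu^\epsilon(G)=\mathbb E_\mu\big(G'(\Psi_\epsilon L)\,\partial_\epsilon\Psi_\epsilon L\big)_{00}=O(\|G'\|_\infty).$$

So $D(G)=\frac d{d\epsilon}\nu^\epsilon(G)|_{\epsilon=0}$ exists for all $G\in C^1(I)$ and is a continuous linear functional. For polynomial $G$, antisymmetry of the Poisson bracket gives

$$D(G)=-\mathbb E_\mu\{f,\operatorname{tr}G(L)\}.\tag{6.1}$$

In particular, $D(1)=D(\lambda)=0$. We will show that $D=0$.

Restrict the time-$t$ matrix $L_t$ to $[-N,N]$, with $c_0$ large. Fix an interval $J$ as in §5, and put $F=\sum_{x\in tJ}f_x$.

*Convexity.* The function $V_t$ is convex in $(q,b)$, by an argument going back to Kingman [20]. Conjugation by $(-1)^x$ makes the off-diagonal entries of $-L$ positive. The minor in $V_t$ is a diagonal entry of the exponential of the induced generator on an exterior power. This generator has diagonal entries linear in $b$, and its off-diagonal entries are $0$ or some $a_x$. The Dyson series therefore writes the minor as a positive mixture of exponentials of linear functions of $(q,b)$. Consequently

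$$\epsilon\,\mathcal X_F\cdot\nabla V_t\le V_t\big((q,b)+\epsilon\mathcal X_F\big)-V_t(q,b).\tag{6.2}$$

*The left side has mean $o(1)$.* By (2.2),

$$t^2V_t=\sum_{x=-N}^0\big(q_x\circ\Phi_{-t\lambda}-q_x+tb_x\big).$$

The second term contributes $O(t)$ to $t^2\mathcal X_F\cdot\nabla V_t$. The third contributes zero, because $F$ depends on $q$ only through differences on one side of the origin. Since the flow is symplectic,

$$\{q_x\circ\Phi_{-t\lambda},F\}=\big(\partial_{b_x}(F\circ\Phi_{t\lambda})\big)\circ\Phi_{-t\lambda}.$$

By finite propagation speed, we may evaluate these derivatives for the infinite chain at $L_0$, with exponentially small error.

Let $\mathfrak s_x=(\varrho'/\varrho)(b_0)\circ\theta^x$. By (S), this stationary sequence is integrable and has mean zero. Integration by parts gives

$$\mathbb E\sum_{x=-N}^0\partial_{b_x}(F\circ\Phi_{t\lambda})(L_0)=-\mathbb E\Big[F(L_t)\sum_{x=-N}^0\mathfrak s_x\Big].$$

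This is $o(t^2)$, by the bound $|F|\le Ct$ and the $L^1$ ergodic theorem.

*The right side.* Both chains in (6.2) are tame. Indeed, for small $\epsilon$ the perturbation is injective on the convex set $\{r_x\ge0,\ |b_x|\le1\}$, and its Jacobian is at least $e^{-CN}$.

By Proposition 4, the unperturbed chain satisfies the assumptions of §5 with $\nu_y\equiv\nu$. Along a subsequence, the perturbed chain satisfies them with $\mathbb E\nu'=\nu^\epsilon$. Apply Lemma 6 to (6.2), divide by $\delta$, and let $\delta\to0$. This gives

$$(\nu^\epsilon-\nu)\big(\mathcal M\varphi_{y}(v)\big)\ge0\qquad\text{for all }y\ne0 .$$

Integrating in $y$, we get $(\nu^\epsilon-\nu)(\mathcal M\varphi(v))\ge0$ for every convex $\varphi\in C^2$ with $\varphi(0)=\varphi'(0)=0$. Both signs of $\epsilon$ are allowed, so $D(\mathcal M\varphi(v))=0$.

The functions $\mathcal M1$ and $\mathcal Mv$ are affine, so this identity extends to all $\varphi\in C^2$. By Lemma 2, $v$ is a $C^1$ diffeomorphism onto its image, and the functions $\mathcal M\varphi(v)$ are dense in $C^1(I)$. Hence $D=0$.

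Let $X=\{\cdot,\operatorname{tr}G(L)\}$. By (6.1), $\mathbb E_\mu Xf=0$ for every local polynomial $f$. The vector field is polynomial on $\ell^\infty$, so $f\circ\Phi_{sG'}=\sum_ks^kX^kf/k!$ converges uniformly for $|s|<s_0$, with $s_0$ independent of $f$. Invariance follows. ∎

## 7. Classification of invariant states

**Proposition 8.** *Let $\mu$ be a sharp finite-entropy state with regular parameters, invariant under all $\Phi_g$. Then $\mu$ is ergodic and is given by the construction in Theorem A.*

The proof moves the weights of individual eigenvalues. Such deformations also appear, for white noise, in [11].

*Proof.* **Step 1: pure point spectrum.** By invariance, finite propagation speed, (5.1) and Lemma 6,

$$\mathbb E\sum_{x\le0<y}g(L)_{xy}^2=\nu(v\,\mathcal Mv)=\nu(vg)\le n(g^2).\tag{7.1}$$

The inequality follows from Cauchy–Schwarz and (2.6). By Fatou's lemma, the bound extends to indicators of intervals.

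Sum over the dyadic intervals $J$ of one generation. Stationarity gives

$$\mathbb E\sum_J\sum_y|y|\,1_J(L)_{0y}^2\le2P,\qquad\text{while}\qquad\sum_J\sum_y1_J(L)_{0y}^2=1 .$$

As the mesh tends to zero, $\sum_J1_J(L)_{0y}^2\to\sum_\lambda1_{\{\lambda\}}(L)_{0y}^2$. The first-moment bound prevents loss of mass in $y$. So $L$ has pure point spectrum almost surely. Its eigenvalues are simple because all $a_x>0$.

Let $u_\lambda$ be the eigenbasis and $\Pi$ the orthogonal projection onto $F_0$. Put $p_\lambda=\|\Pi u_\lambda\|^2\in(0,1)$. The same limit gives

$$\mathbb E\sum_\lambda p_\lambda(1-p_\lambda)\le P.\tag{7.2}$$

**Step 2: counting eigenvalues.** Let

$$y_\lambda=\log\frac{p_\lambda}{1-p_\lambda}=\log\sup_{0\neq w\in F_0}\frac{\langle u_\lambda,w\rangle^2}{\sum_{\lambda'\ne\lambda}\langle u_{\lambda'},w\rangle^2},\qquad \mathcal N_R=\sum_{-R<y_\lambda\le0}\delta_\lambda .$$

We claim that

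$$\mathcal N_R/R\to n\quad\text{weakly, in probability.}\tag{7.3}$$

For bounded Borel $g$, define $y_\lambda^g$ by replacing $F_0$ with $e^{g(L)/2}F_0$. Then $|y^g_\lambda-y_\lambda|\le2\|g\|_\infty$, and $y_\lambda^g=y_\lambda+s$ when $g=s1_{\{\lambda\}}$. Moreover $y^g_\lambda$ is continuous under bounded pointwise convergence of $g$, since the corresponding projections converge strongly.

By (2.1), the intensity measure of $\{(\lambda,y_\lambda^g)\}$ does not depend on the polynomial $g$. By (7.2) and dominated convergence, this extends to $g=s1_J$. Restrict to $\lambda\in J$, sum over dyadic $J$, and let the mesh tend to zero. We find that the intensity of $\{y_\lambda\}$ is translation invariant. By (7.2), it equals $c\,dy$ with $c\le P$. Thus $\mathbb E\mathcal N_R(I)\le PR$.

For the lower bound, let $f\ge0$ be continuous and supported where $2\gamma<\beta'<\beta$. The transfer matrices are expressed through ratios $\det(\lambda-L_B)/\prod a_x$. Bound the determinants by their moduli at $\lambda+i\eta$ and use sharpness. Almost surely, for large $k$,

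$$\sum_{x=1}^ku_\lambda(x)^2\le p_\lambda e^{\beta'k}\qquad\text{for all eigenvalues }\lambda\in\operatorname{supp}f .$$

Therefore

$$\sum_{x=1}^kf(L)_{xx}\le\mathcal N_{\beta k}(f)+\|f\|_\infty\Big(\sum_{y_\lambda>0}(1-p_\lambda)+e^{\beta'k}\sum_{y_\lambda\le-\beta k}e^{y_\lambda}\Big).$$

The last bracket has bounded mean. Hence $\mathcal N_R(f)/R\ge\nu(f)/\beta-o(1)$ in probability. A partition of unity gives $\mathcal N_R(f)/R\ge n(f)-o(1)$ for all continuous $f\ge0$. Together with $\mathbb E\mathcal N_R(I)\le PR$, this proves (7.3).

**Step 3: cutting the chain.** For a set $S$ of eigenvalues, let $\mathcal H_S$ be the closed span of their eigenvectors and $\pi_S$ the projection onto it. Call $S$ a *cut* if $F_0$ is the graph of a Hilbert–Schmidt operator $C:\mathcal H_S\to\mathcal H_{S^c}$.

Consider the determinantal random set $\mathbf X$ of eigenvalues with kernel $\Pi$, so that $\mathbb P(S\subset\mathbf X)=\det\Pi|_S$ [21]. By (7.2) and Borel–Cantelli, it differs from $\{p_\lambda>\frac12\}$ in finitely many elements. Its law is therefore atomic.

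For an atom $S$, the Fredholm determinants of $\Pi|_S$ and $(1-\Pi)|_{S^c}$ are positive. So $\pi_S:F_0\to\mathcal H_S$ is bijective. Since $\Pi-\pi_S$ is Hilbert–Schmidt, $S$ is a cut.

Conversely, for a cut we have $\Pi|_S=(1+C^*C)^{-1}$, and $\Pi|_{S\cup\{\lambda\}}$ is singular for each $\lambda\notin S$. Thus $\mathbb P(\mathbf X=S)=\det(1+C^*C)^{-1}$. In particular,

$$0<\sum_{\text{cuts}}e^{-\|C\|_{HS}^2}\le1 .\tag{7.4}$$

Fix a cut. For $k\ge1$ put $w_k=\delta_k-(1+C)\pi_S\delta_k$, the projection of $\delta_k$ onto $\mathcal H_{S^c}$ along $F_0$. The vectors $w_1,\dots,w_k$ span $\mathcal H_{S^c}\cap F_k$, and so do $w_1,Lw_1,\dots,L^{k-1}w_1$. Hence $w_1$ is cyclic in $\mathcal H_{S^c}$. Let $\rho^+$ be its normalized spectral measure.

We have $\|w_k-\delta_k\|\to0$ and $w_k(k)=1$. So the Gram–Schmidt vectors of $(w_k)$ are also asymptotic to $\delta_k$. Consequently:

$$\text{the Jacobi coefficients of }\rho^+\text{ differ from }(a_k,b_k)\text{ by }o(1)\text{ as }k\to\infty.\tag{7.5}$$

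Define $\rho^-$ on $S$ symmetrically. Pair the identity $(1-\Pi)L\Pi=a_0\delta_1\delta_0^*$ with $u_\lambda+Cu_\lambda\in F_0$ and $u_{\lambda'}-C^*u_{\lambda'}\in F_0^\perp$. This gives

$$(\lambda'-\lambda)\,C_{\lambda'\lambda}=a_0\,(u_\lambda+Cu_\lambda)(0)\,\langle u_{\lambda'},w_1\rangle .$$

It follows that

$$\Omega:=\sum_{\lambda\in S,\,\lambda'\notin S}C_{\lambda'\lambda}^2\,\delta_{(\lambda,\lambda')}=\mathrm{const}\cdot\frac{\rho^-(d\lambda)\,\rho^+(d\lambda')}{(\lambda-\lambda')^2}.$$

Let $\kappa$ be the second marginal of $\Omega$. Then $\Omega$ and the pair $(\rho^-,\kappa)$ determine each other. Also $\rho^+$ is proportional to $\kappa/m$, where

$$m(\lambda')=\int\frac{\rho^-(d\lambda)}{(\lambda-\lambda')^2}\ge1.$$

**Step 4: $\kappa$ is a gamma process.** Let $\mathcal Q$ be the measure on pairs $(L,S)$ given by $\mu$ times counting measure on cuts. By (7.4), $e^{-|\kappa|}\mathcal Q$ can be normalized to a probability measure $\mathbf Q$, where $|\kappa|$ denotes total mass. The $L$-marginal of $\mathbf Q$ is equivalent to $\mu$.

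By (2.1), $\Phi_g$ preserves cuts and multiplies $\Omega$ by $e^{g(\lambda')-g(\lambda)}$. So the distribution of $\Omega$ under $\mathcal Q$ is invariant under these multiplications. This distribution is finite on sets of bounded mass. By dominated convergence, the invariance extends to dyadic step functions $g$.

Mark $k$ distinct atoms $\lambda_1',\dots,\lambda'_k$ of $\kappa$, with counting measure on the marks. The marked distribution is invariant under $g=\sum_is_i1_{J_i}$, where $J_i$ is the dyadic interval of a fixed generation containing $\lambda_i'$. Test this against $\prod_i\kappa(\{\lambda_i'\})$ times a bounded continuous function that vanishes for large $|\kappa|$, and let the mesh tend to zero.

By dominated convergence, the marked distribution is invariant under arbitrary translations of the $k$ logarithmic masses, with $\rho^-$ and all other atoms fixed. It is therefore Lebesgue measure in these $k$ variables.

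Now condition, under $\mathbf Q$, on three things: $\rho^-$, the atoms of $\kappa$ of mass at most $e^{-R}$, and the locations of the remaining atoms. The logarithmic masses of the remaining atoms are then independent, with density

$$z_R^{-1}e^{-e^y}1_{y>-R},\qquad z_R\sim R .$$

For $\lambda\notin S$ we have $p_\lambda\le\kappa(\{\lambda\})\le(1+\|C\|^2)p_\lambda$. By (7.3), the counting measure of these locations, divided by $z_R$, therefore tends to $n$ in probability.

For continuous compactly supported $\varphi\ge0$, the conditional Laplace functional thus satisfies

$$\prod_\lambda\Big(1-z_R^{-1}\!\int(1-e^{-\varphi(\lambda,y)})e^{-e^y}dy\Big)\longrightarrow\exp\Big(-\!\iint(1-e^{-\varphi})e^{-e^y}dy\,dn\Big).$$

So under $\mathbf Q$, the atoms $(\lambda,w)$ of $\kappa$ form a Poisson process with intensity $n(d\lambda)\,e^{-w}dw/w$, independent of $\rho^-$. This is the gamma process. Its normalization has the law (1.1), by [22].

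**Step 5: identifying $\mu$.** By the reflection $x\mapsto1-x$, the first marginal of $\Omega$ is also a gamma process. It dominates a multiple of $\rho^-$, so $\sum_\lambda\rho^-(\{\lambda\})^{1/4}<\infty$. Since $n$ has a bounded density, $\int m^{1/4}dn<\infty$.

Given $\rho^-$, the atoms of $\kappa/m$ are Poisson with intensity $n(d\lambda)\,e^{-m(\lambda)w}dw/w$. This is smaller than the gamma intensity by a measure of finite mass $\int\log m\,dn$. Hence the law of $\rho^+$ is absolutely continuous with respect to the law of (1.1).

A finite permutation of the pairs $(\beta_j,\lambda_j)$ changes only finitely many masses in (1.1). Apply (2.4) to finite truncations of this measure. It shows that such a permutation changes the $k$-th Jacobi coefficients by $o(1)$. By the Hewitt–Savage law, the upper and lower limits of the Cesàro averages of $f(\theta^x\mathbf J)$ are almost surely constants, depending only on $n$ and $f$.

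By absolute continuity and (7.5), both constants equal the limit of the Cesàro averages of $f(\theta^xL)$, for $\mu$-almost every $L$. So $\mu$ is ergodic, and both constants equal $\mu(f)$. ∎

## 8. Proofs of the theorems

*Proof of Theorem A.* Take $\mu'\in\mathcal S$. Average $\Phi_g\mu'$ over $g=\sum_{m=1}^kc_m\lambda^m$, with $c$ uniform in $[-k,k]^k$. Every limit point as $k\to\infty$ is invariant under the hierarchy. By Corollary 5, it lies in $\mathcal S$ and has entropy at least $h(\mu')$.

Proposition 8 gives uniqueness, ergodicity and the explicit description. Since $\mu'$ was arbitrary, the invariant state maximizes entropy on $\mathcal S$. ∎

*Proof of Theorem B.* The parameters are regular by Lemma 1. By Corollary 5 and Proposition 7, every limit point of $\mu_t$ lies in $\mathcal S$ and is invariant under the hierarchy. By Theorem A, it equals $\mathsf G_{\nu,r}$. Compactness gives $\mu_t\to\mathsf G_{\nu,r}$. ∎

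As a consequence, the mean currents relax to the values predicted in [5,6], by polarization of (7.1). For example, the mean force between neighbours satisfies

$$\lim_{t\to\pm\infty}\mathbb E\,e^{-r_0(t)}=\int\lambda\,v(\lambda)\,\nu(d\lambda),\qquad v=\mathcal M^{-1}\big(\lambda-\nu(\lambda)\big).$$

## References

1. T. Dudnikova, A. Komech, N. Ratanov, Yu. Suhov, On convergence to equilibrium distribution, II, *J. Stat. Phys.* 108 (2002).
2. C. Boldrighini, A. Pellegrinotti, L. Triolo, Convergence to stationary states for infinite harmonic systems, *J. Stat. Phys.* 30 (1983).
3. R. Dobrushin, Yu. Suhov, Time asymptotics for some degenerate models of evolution of systems with an infinite number of particles, *J. Soviet Math.* 16 (1981).
4. V. Jakšić, C.-A. Pillet, Ergodic properties of classical dissipative systems I, *Acta Math.* 181 (1998).
5. H. Spohn, Generalized Gibbs ensembles of the classical Toda chain, *J. Stat. Phys.* 180 (2020).
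6. B. Doyon, Generalized hydrodynamics of the classical Toda system, *J. Math. Phys.* 60 (2019).
7. A. Guionnet, R. Memin, Large deviations for Gibbs ensembles of the classical Toda chain, *Electron. J. Probab.* 27 (2022).
8. T. Grava, A. Guionnet, K. Kozlowski, A. Little, Large deviations of the periodic Toda chain, arXiv:2604.00635.
9. A. Aggarwal, Asymptotic scattering relation for the Toda lattice, arXiv:2503.08018; Effective velocities in the Toda lattice, arXiv:2503.11407.
10. A. Aggarwal, M. Nicoletti, Fluctuations for the Toda lattice, arXiv:2604.14346.
11. L. Zhang, B. Liu, Mixing of the white noise KdV flow on the line, arXiv:2612.17147.
12. A. Aggarwal, M. Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.
13. F. Nakano, H. D. Trinh, K. D. Trinh, The spectral measures of random Jacobi matrices related to beta ensembles at high temperature and Dirichlet processes, arXiv:2601.13674.
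14. G. Teschl, *Jacobi Operators and Completely Integrable Nonlinear Lattices*, AMS, 2000.
15. J. Moser, Finitely many mass points on the line under the influence of an exponential potential, *Lecture Notes in Phys.* 38 (1975).
16. P. Deift, L.-C. Li, C. Tomei, Toda flows with infinitely many variables, *J. Funct. Anal.* 64 (1985).
17. I. Dumitriu, A. Edelman, Matrix models for beta ensembles, *J. Math. Phys.* 43 (2002).
18. B. Simon, Kotani theory for one dimensional stochastic Jacobi matrices, *Comm. Math. Phys.* 89 (1983).
19. C. Pouchol, Random Leja points, arXiv:2406.11499.
20. J. F. C. Kingman, A convexity property of positive matrices, *Quart. J. Math.* 12 (1961).
21. R. Lyons, Determinantal probability measures, *Publ. Math. IHÉS* 98 (2003).
22. T. Ferguson, A Bayesian analysis of some nonparametric problems, *Ann. Statist.* 1 (1973); J. Sethuraman, A constructive definition of Dirichlet priors, *Statist. Sinica* 4 (1994).
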